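\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{bm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\renewcommand{\vec}[1]{\bm{#1}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\avg}{\mathop{\mathbb{E}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Systems of forms in polynomially many variables\\ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
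\maketitle

\begin{abstract}
Let $K$ be any global function field, of characteristic $p$. We prove the Hardy--Littlewood asymptotic formula and weak approximation for a general system of $R$ forms of degree $d$ over $K$ in $n\geq C_p d^4R$ variables. This bound is both linear in $R$ and polynomial in $d$, and we assume neither that $p>d$ nor that the constant field is large. Over $\bbF_q(t)$ we also count the solutions in irreducible polynomials, with the same number of variables, and we treat all but an exponentially small proportion of the systems with coefficients in $\bbF_q$, even when $q=2$. In place of Weyl differencing we use the Jordan form of a multiplication operator, for which we establish a repulsion principle.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}\label{sec:main}

Let $K$ be a global function field of genus $g$ and characteristic $p$, with full constant field $\bbF_q$. At each place $v$ let $O_v$ be the completed valuation ring, $\varpi_v$ a fixed uniformiser and $q_v$ the size of the residue field. Let $\vec F=(F_1,\dotsc,F_R)$ be a system of forms of degree $d\geq 2$ in $n$ variables over $K$, and let $X\subset\bbP^{n-1}_K$ be the variety which they define.

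A \emph{box} is a set $\Omega=\prod_v\Omega_v$, where $\Omega_v$ is a coset of $\varpi_v^{m_v}O_v^n$ in $O_v^n$ and $m_v=0$ for almost all $v$. The \emph{full box} has $m_v=0$ for all $v$. Given a divisor $E=\sum_vE_v\,v$ of degree $e\geq0$, put
\[
N(E;\Omega)=\#\{\vec x\in K^n:\vec F(\vec x)=\vec 0,\ \varpi_v^{E_v}\vec x\in\Omega_v\text{ for all }v\}.
\]
If $K=\bbF_q(t)$, $E=e\infty$ and $\Omega$ is full, this counts the solutions in polynomials of degree at most $e$. The Hardy--Littlewood formula is the statement that
\begin{equation}\label{eqn:HL}
N(E;\Omega)=\frakS\, q^{(n-dR)e}+O\bigl(q^{(n-dR-\delta)e}\bigr),
\qquad
\frakS=q^{(n-R)(1-g)}\prod_v\sigma_v,
\end{equation}
for some $\delta>0$. Here
\begin{equation}\label{eqn:sigma}
\sigma_v=\lim_{k\to\infty}q_v^{Rk}\,\mu_v\{\vec x\in O_v^n:v(F_r(\vec x))\geq k\text{ for all }r\},
\end{equation}
and $\mu_v$ is the restriction to $\Omega_v$ of the Haar probability measure on $O_v^n$. The existence of these limits and the absolute convergence of their product are part of the statement.

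Birch's method~\cite{birch} needs a number of variables exponential in $d$. When the characteristic and the constant field are large, much less is now known to suffice for one equation.

\begin{theorem}[Hase-Liu~\cite{haseliu}]\label{thm:haseliu}
Let $K=\bbF_q(t)$ and $R=1$, and let $X$ be smooth. If $p>d$, $q>(d-1)^4$ and $n\geq 4d(d-1)$, then \eqref{eqn:HL} holds for $E=e\infty$ and the full box.
\end{theorem}

For any one field this concerns only finitely many degrees. Our result applies to every field, every degree and any number of equations. Set
\[
\kappa=\min\{p,d\}^5\log p .
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Suppose that
\begin{equation}\label{eqn:n}
n\geq C_0\,\kappa\, d^4R.
\end{equation}
Then the space of systems of $R$ forms of degree $d$ in $n$ variables has a nonempty Zariski open subset $U$, defined over $\bbF_p$, such that the following hold for every global function field $K$ of characteristic $p$ and every $\vec F\in U(K)$.
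\begin{enumerate}[(i)]
\item\label{itm:HL} The formula \eqref{eqn:HL} holds for every box, with $\delta=\frac12$.
\item\label{itm:manin} The variety $X$ is a smooth complete intersection which satisfies weak approximation. The number of points in $X(K)$ of height $q^e$ is
\begin{equation}\label{eqn:manin}
\frac{h_K\,\frakS}{(q-1)\zeta_K(n-dR)}\,q^{(n-dR)e}+O\bigl(q^{(n-dR-1/2)e}\bigr),
\end{equation}
where $h_K$ is the class number and $\frakS>0$ is the constant attached to the full box.
\item\label{itm:primes} Let $K=\bbF_q(t)$ and let $\Lambda$ be the von Mangoldt function on $\bbF_q[t]$. With $\delta=1/(2R+11)$ we have
\begin{equation}\label{eqn:primes}
\sum_{\substack{x_1,\dotsc,x_n\text{ monic}\\ \deg x_i=e,\ \vec F(\vec x)=\vec 0}}
\Lambda(x_1)\dotsm\Lambda(x_n)
=q^{(n-dR)e}\Bigl(q^{-R}\prod_v\sigma_v^*+O(q^{-\delta e})\Bigr).
\end{equation}
Here $\sigma_v^*$ is given by \eqref{eqn:sigma}, with $\mu_v$ the Haar probability measure on $(O_v^\times)^n$ for $v\neq\infty$ and on $(1+t^{-1}O_\infty)^n$ for $v=\infty$. The product converges absolutely, and it is positive if each of these groups contains a nonsingular zero of $\vec F$.
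\end{enumerate}
\end{theorem}

Over $\bbF_2(t)$, for example, $O(d^4R)$ variables suffice. A formula of the shape \eqref{eqn:manin} is only expected when $n>dR$, so the order of growth in $R$ is the conjectured one.

A Zariski open set may have no points over a small finite field. So Theorem~\ref{thm:main} need not apply to any system with constant coefficients, which is the case in which \eqref{eqn:manin} counts morphisms $\bbP^1\to X$ over $\bbF_q$. We treat this case separately.

\begin{theorem}\label{thm:random}
Suppose that \eqref{eqn:n} holds, and let $K=\bbF_q(t)$. Choose the coefficients of $\vec F$ independently and uniformly from $\bbF_q$. Then with probability at least $1-q^{-12d^2R}$, parts \ref{itm:HL} and \ref{itm:primes} of Theorem~\ref{thm:main} hold, the count \eqref{eqn:manin} holds with $\frakS>0$, and the nonsingular points of $X$ satisfy weak approximation.
\end{theorem}

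Both theorems follow from an explicit criterion, Theorem~\ref{thm:criterion} below. They have two limitations. The criterion is not implied by smoothness, so we do not treat every smooth complete intersection. The method also depends on linear algebra in characteristic $p$, and proves nothing over $\bbQ$.

\subsection{Related work}\label{sec:related}

We first recall the position over $\bbQ$. Birch~\cite{birch} handles smooth complete intersections in about $d2^{d-1}R^2$ variables. Rydin Myerson made the dependence on $R$ linear. He requires $n\geq 9R$ for smooth systems of quadrics~\cite{rmQuad}, $n\geq25R$ for smooth systems of cubics~\cite{rmCubic}, and $n>d2^dR+R$ for general systems of degree $d$~\cite{rmGeneral}. For quadrics Kim and Yeon~\cite{kimYeon} reach $n\geq 4R+1$. For a single form there are improvements by Browning and Prendiville~\cite{bp} and by Diao and Wurzinger~\cite{dw}. To our knowledge, every condition which is known to give the asymptotic formula on a Zariski open set of forms over $\bbQ$ is exponential in $d$.

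Over $\bbF_q(t)$ with $p>d$, Lee~\cite{lee} proved the analogue of Birch's theorem. Browning, Vishe and Yamagishi~\cite{bvy} adapted Rydin Myerson's method to this setting, obtaining a condition linear in $R$ and exponential in $d$. Theorem~\ref{thm:haseliu} develops an approach of Pugin~\cite{pugin} and Sawin~\cite{sawin} based on \'etale cohomology, in which $q$ has to be large enough to outweigh certain Betti numbers. We use Hase-Liu's formulation of the circle method on an arbitrary curve~\cite{haseliuGenus}.

Our estimate for exponential sums comes from complexity theory. Building on Smolensky's method~\cite{smolensky}, Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola~\cite{chlltv} proved correlation bounds against polynomials of degree $d$ with a loss of $d^2$ in place of $2^d$. Li~\cite{li} then gave a criterion over $\bbF_2$ in terms of the rank of multiplication by the leading form. The case $p=2$ of Lemmas~\ref{lem:rank}\ref{itm:additive} and~\ref{lem:bias} below is in \cite{li}. So is a recursive construction from elementary symmetric polynomials, of which \S\ref{sec:construction} is a version for all $p$.

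\subsection{Reduction to a condition on Jordan blocks}\label{sec:reduction}

Our criterion is phrased in terms of the following invariant.

\begin{definition}\label{def:rank}
For $0\leq a\leq p$ write $[a]=\sin(\pi a/p)/\sin(\pi/p)$. Let $f$ be a form of positive degree in $N$ variables over a field $\bbF$ of characteristic $p$, and let
\[
\calA_N=\bbF[x_1,\dotsc,x_N]/(x_1^p,\dotsc,x_N^p).
\]
Since $f^p=0$ in $\calA_N$, multiplication by $f$ is a nilpotent operator whose Jordan blocks have sizes $a_1,a_2,\dotsc\leq p$. We define the \emph{Jordan rank} $\nu(f)\in[0,\infty]$ by
\[
p^{-\nu(f)}=p^{-N}\sum_i[a_i].
\]
\end{definition}

The ideal $(x_1^p,\dotsc,x_N^p)$ contains the $p$th power of every linear form, so $\nu(f)$ does not depend on the choice of coordinates. It is unchanged if we extend $\bbF$, apply an automorphism of $\bbF$, or multiply $f$ by a nonzero scalar.

\begin{definition}\label{def:good}
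Write $\vec x=(\vec z,\vec y)$, where $\vec z$ has $n'=\lfloor n/2\rfloor$ entries and $\vec y$ has $n''=n-n'$ entries. Let $G_r$ be the part of $F_r$ which has degree $d-1$ in $\vec z$ and degree $1$ in $\vec y$. A system $\vec F$ over a field $\bbF$ is \emph{good over $\bbF$} if
\[
\nu(\vec\beta\cdot\vec G)\geq 12d^2R\qquad\text{for all }\vec\beta\in\bbF^R\setminus\{\vec0\}.
\]
\end{definition}

The body of the paper proves the next two results.

\begin{theorem}\label{thm:criterion}
Let $\vec F$ be a system over $K$. Suppose that there is a place $P$ at which $\vec F$ has integral coefficients, and that the reduction of $\vec F$ is good over the residue field of $P$. Then parts \ref{itm:HL} and \ref{itm:primes} of Theorem~\ref{thm:main} hold for $\vec F$. Moreover $\frakS>0$ if every $\Omega_v$ contains a nonsingular zero of $\vec F$.
\end{theorem}

\begin{proposition}\label{prop:construction}
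There is a form $\Phi(\vec z,\vec y)$ over $\bbF_p$, of bidegree $(d-1,1)$ and in $O(\kappa d^2)$ variables, with $\nu(\Phi)\geq1$. The implied constant is absolute.
\end{proposition}

We now deduce the main theorems, using the formal properties of $\nu$ from \S\ref{sec:jordan}. Put $B=12d^2R$. If $C_0$ is large enough, then \eqref{eqn:n} leaves room for $40B$ copies $\Phi_1,\dotsc,\Phi_{40B}$ of $\Phi$ in disjoint sets of the variables $\vec z,\vec y$. By Lemma~\ref{lem:rank}\ref{itm:additive}, for any scalars $c_j$ we have
\begin{equation}\label{eqn:weight}
\nu\Bigl(\sum_jc_j\Phi_j\Bigr)\geq\#\{j:c_j\neq0\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:rank}\ref{itm:closed}, the pairs $(\vec F,\vec\beta)$ with $\vec\beta\in\bbP^{R-1}$ and $\nu(\vec\beta\cdot\vec G)<B$ form a closed set defined over $\bbF_p$. As $\bbP^{R-1}$ is proper, the systems which are good over $\Fbar$ form an open set defined over $\bbF_p$.

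This set is nonempty. Indeed, take distinct $u_j\in\Fbar$ and let $F_r=\sum_ju_j^{r-1}\Phi_j$. In a nontrivial linear combination of these forms at most $R-1$ of the $\Phi_j$ have coefficient zero, so the system is good by \eqref{eqn:weight}. Let $U$ be the intersection of this open set with the nonempty open set of smooth complete intersections.

Let $\vec F\in U(K)$. Some polynomial over $\bbF_p$ vanishes on the complement of $U$ but not at $\vec F$, and its value at $\vec F$ is a unit at almost all places. So almost all reductions of $\vec F$ lie in $U$, and Theorem~\ref{thm:criterion} gives \ref{itm:HL} and \ref{itm:primes}.

Since $n>d^2R$, the Tsen--Lang theorem~\cite{lang} shows that $X(K)\neq\emptyset$. Thus each $O_v^n$ contains a nonsingular zero of $\vec F$. Given points of $X$ over finitely many completions $K_v$, let $\Omega_v$ be a small neighbourhood of an integral representative at those places, and let $\Omega_v=O_v^n$ elsewhere. Then $\frakS>0$, so $N(E;\Omega)>0$ for large $e$. This proves weak approximation.

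Finally take the full box, and let $E$ run over representatives of the $h_K$ divisor classes of degree $e$. Each point of height $q^e$ arises from exactly one $E$, and from exactly $q-1$ vectors which are counted by $N(E;\Omega)$ but by no $N(E-D;\Omega)$ with $D>0$. By M\"obius inversion the number of these vectors is
\[
\sum_{D\geq0,\ \deg D\leq e}\mu(D)\bigl(N(E-D;\Omega)-1\bigr).
\]
There are $O(q^m)$ effective divisors of degree $m$, and $n-dR\geq2$. Inserting \eqref{eqn:HL} therefore gives \eqref{eqn:manin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
Fix $\vec\beta\in\bbF_q^R\setminus\{\vec0\}$. The form $\vec\beta\cdot\vec G$ is uniformly distributed among forms of bidegree $(d-1,1)$. Consider one coset $\{G+\sum_jc_j\Phi_j:\vec c\in\bbF_q^{40B}\}$ in this space. If two of its members have Jordan rank less than $B$, then by Lemma~\ref{lem:rank}\ref{itm:subadditive} and \eqref{eqn:weight} their vectors $\vec c$ agree in at least $38B$ places. So the proportion of such members is at most
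\[
\binom{40B}{2B}q^{-38B}\leq 2^{12B}q^{-38B}\leq q^{-26B}.
\]
Summing over $\vec\beta$, we find that $\vec F$ is good over $\bbF_q$ with probability at least $1-q^{-B}$. In that event Theorem~\ref{thm:criterion} applies, with $P$ any place of degree one.

The remaining claims follow as in the previous proof, once we know that a good system has a nonsingular zero in $\bbF_q^n$. By Corollary~\ref{cor:weighted} and orthogonality, the proportion of $\vec x\in\bbF_q^n$ with $\vec F(\vec x)=\vec0$ is at least $q^{-R}(1-q^{R-B/4})\geq\frac12q^{-R}$. On the other hand, for $\vec\beta\neq\vec0$ the proportion with $\nabla(\vec\beta\cdot\vec F)(\vec x)=\vec0$ is
\[
\avg_{\vec x,\vec u\in\bbF_q^n}\psi\bigl(\vec u\cdot\nabla(\vec\beta\cdot\vec F)(\vec x)\bigr).
\]
The form in this sum restricts to $\vec\beta\cdot\vec G$ when $\vec x=(\vec z,\vec0)$ and $\vec u=(\vec0,\vec y)$. So the proportion is at most $q^{-B}$, by Lemmas~\ref{lem:rank}\ref{itm:restrict} and~\ref{lem:bias}. As $q^{R-B}<\frac12q^{-R}$, some zero is nonsingular.
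\end{proof}

\subsection{Outline of remaining steps}\label{sec:outline}

The circle method expresses $N(E;\Omega)$ as a sum of normalised exponential sums $S(\alpha)$, where $\alpha$ is a linear functional on $R$ copies of a Riemann--Roch space. We regard $\alpha\circ\vec G$ as a single form over $\bbF_q$ in about $ne$ variables, and argue as follows.

\begin{enumerate}[(1)]
\item\label{step:bias} We show that $|S(\alpha)|\leq q^{-\nu(\alpha\circ\vec G)/4}$. The proof uses Cauchy's inequality twice, whatever the degree. It allows arbitrary bounded weights on $\vec z$ and on $\vec y$, which is why irreducible solutions need no further variables.

\item\label{step:degenerate} Expand $\alpha$ at the place $P$. If its last nonzero coefficient is at distance $k$ from the nearer end of the expansion, then $\alpha\circ\vec G$ degenerates to a direct sum of about $\min\{k,e\}/d$ forms of the type $\vec\beta\cdot\vec G$. So its Jordan rank is large. Hase-Liu~\cite{haseliu} uses a similar degeneration, with convex weights, for a Jacobian ideal.

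\item\label{step:repel} The Jordan rank is subadditive. Applying \ref{step:degenerate} to differences $\alpha-\alpha'$, we find that few $\alpha$ have small Jordan rank. This is the repulsion principle of Rydin Myerson~\cite{rmQuad,rmCubic}, with $\nu$ in the role of his auxiliary inequality. Applying \ref{step:degenerate} to multiples of $\alpha$ shows that these $\alpha$ lie on the major arcs.
\end{enumerate}

The need for a general system enters through the size of $\nu$. When $p=2$, a product of $d$ independent linear forms has $2^{-\nu}=1-2^{1-d}$. A sum of polynomially many such products therefore has very small Jordan rank, however small its singular locus.

\subsection{Structure of this paper}\label{sec:structure}

Step~\ref{step:bias} is carried out in \S\ref{sec:jordan}, and steps \ref{step:degenerate} and \ref{step:repel} in \S\ref{sec:repulsion}. In \S\ref{sec:major} we evaluate the major arcs and complete the proof of Theorem~\ref{thm:criterion}. Proposition~\ref{prop:construction} is proved in \S\ref{sec:construction}, which relies only on \S\ref{sec:jordan}.

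\subsection{Notation}\label{sec:notation}

We write $\avg$ for an average over a finite set, and we put $\zeta=\exp(2\pi i/p)$ and $\psi(u)=\zeta^{\Tr_{\bbF_q/\bbF_p}u}$. Forms are formal polynomials, and $f\oplus f'$ is the sum of two forms of the same degree in disjoint sets of variables. A zero of $\vec F$ is \emph{nonsingular} if the Jacobian matrix has rank $R$ there. The height of a point of $\bbP^{n-1}(K)$ is $\prod_v\max_iq_v^{-v(x_i)}$.

For a divisor $D$ we set $L(D)=\{u\in K:v(u)\geq-D_v\text{ for all }v\}$ and $\ell(D)=\dim_{\bbF_q}L(D)$. By the Riemann--Roch theorem $\ell(D)\geq\deg D+1-g$, with equality when $\deg D\geq2g-1$. In the asymptotic formulae, and in \S\S\ref{sec:repulsion}--\ref{sec:major}, constants may depend on $K$, $\vec F$, $P$ and $\Omega$, but not on $E$.

\section{Jordan blocks and exponential sums}\label{sec:jordan}

In this section a \emph{module} is a finite-dimensional vector space $V$ over a field $\bbF$ of characteristic $p$, together with an operator $T$ satisfying $T^p=0$. A tensor product of modules carries the operator $T\otimes1+1\otimes T$, whose $p$th power again vanishes. Let $J_a$ be the Jordan block of size $a$. If $V=\bigoplus_iJ_{a_i}$ we put $\Delta(V)=\sum_i[a_i]$.

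Part~\ref{itm:mult} of the next lemma is a standard fact from modular representation theory; compare Green~\cite{green}. We include the proof.

\begin{lemma}\label{lem:modules}
Let $V$ and $V'$ be modules.
\begin{enumerate}[(i)]
\item\label{itm:kernels} There are positive constants $\gamma_j$, depending only on $p$, such that
\[
\Delta(V)=\sum_{j=1}^{p-1}\gamma_j\dim\ker T^j-\dim V.
\]
\item\label{itm:blocks} The module $J_a\otimes V$ has at most $\dim V$ Jordan blocks.
\item\label{itm:mult} We have $\Delta(V\otimes V')=\Delta(V)\Delta(V')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number of blocks of size at least $j$ is $\dim\ker T^j-\dim\ker T^{j-1}$. Multiply this by $[j]-[j-1]$ and sum over $1\leq j\leq p$. Partial summation gives \ref{itm:kernels}, with
\[
\gamma_j=2[j]-[j-1]-[j+1]=\bigl(2-2\cos(\pi/p)\bigr)[j]>0.
\]

For \ref{itm:blocks}, write $J_a\otimes V=V[u]/(u^a)$, with operator $u+T$. The number of blocks is the dimension of the cokernel, and the cokernel is $V/T^aV$.

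By \ref{itm:blocks}, every block of $J_p\otimes V$ has size $p$, so $\Delta(J_p\otimes V)=0$. Now let $1\leq a<p$. In $J_2\otimes J_a=\bbF[u,w]/(u^2,w^a)$ we have $(u+w)^a=auw^{a-1}\neq0$ and $(u+w)^{a+1}=0$. There are at most two blocks by \ref{itm:blocks}, and so
\begin{equation}\label{eqn:CG}
J_2\otimes J_a\cong J_{a+1}\oplus J_{a-1}.
\end{equation}
As $[2][a]=[a+1]+[a-1]$, it follows that $\Delta(J_2\otimes V)=[2]\Delta(V)$ for every $V$. Tensoring \eqref{eqn:CG} with $V$ and using induction on $a$, we obtain $\Delta(J_a\otimes V)=[a]\Delta(V)$ for all $a\leq p$. This proves \ref{itm:mult}.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $f$ and $f'$ be forms of the same positive degree over $\bbF$.
\begin{enumerate}[(i)]
\item\label{itm:additive} We have $\nu(0)=0$ and $\nu(f\oplus f')=\nu(f)+\nu(f')$.
\item\label{itm:closed} For each $c$, the conditions $\nu(f)<c$ and $\nu(f)\leq c$ define Zariski closed sets of forms, cut out by equations over $\bbF_p$.
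\item\label{itm:degenerate} Give the variables integer weights, and suppose that every monomial of $f$ has nonnegative weight. If $f_0$ is the part of weight zero, then $\nu(f_0)\leq\nu(f)$.
\item\label{itm:restrict} For any linear map $\phi$ we have $\nu(f\circ\phi)\leq\nu(f)$.
\item\label{itm:subadditive} If $f$ and $f'$ are forms in the same variables, then $\nu(f\pm f')\leq\nu(f)+\nu(f')$.
\item\label{itm:trace} Let $\bbF$ be finite, of degree $h$ over a subfield $\bbF'$. Regard $\Tr_{\bbF/\bbF'}f$ as a form over $\bbF'$ in $h$ times as many variables. Then $\nu(\Tr_{\bbF/\bbF'}f)=h\,\nu(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module attached to $f\oplus f'$ is the tensor product of those attached to $f$ and $f'$. So \ref{itm:additive} follows from Lemma~\ref{lem:modules}\ref{itm:mult}.

By Lemma~\ref{lem:modules}\ref{itm:kernels}, each set in \ref{itm:closed} is a finite union of sets on which the numbers $\dim\ker f^j$ satisfy given lower bounds. These sets are defined by the vanishing of minors.

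For \ref{itm:degenerate} we may take $\bbF$ algebraically closed. If the weights are $w_i$, then $f_\tau=f(\tau^{w_1}x_1,\dotsc,\tau^{w_N}x_N)$ is a polynomial in $\tau$, equal to $f_0$ at $\tau=0$. We have $\nu(f_\tau)=\nu(f)$ for $\tau\neq0$, and the claim follows from \ref{itm:closed}.

If $\phi$ is surjective, then $f\circ\phi=f\oplus0$ in suitable coordinates, and \ref{itm:restrict} holds with equality. If $\phi$ is the inclusion of a coordinate subspace, we apply \ref{itm:degenerate} with weight $0$ on the coordinates of that subspace and weight $1$ on the others. These two cases prove \ref{itm:restrict}. Restricting $f\oplus(\pm f')$ to the diagonal gives \ref{itm:subadditive}.

Over an algebraic closure, a linear change of variables turns $\Tr_{\bbF/\bbF'}f$ into the direct sum of the $h$ conjugates of $f$. So \ref{itm:trace} follows from \ref{itm:additive}.
\end{proof}

\begin{lemma}\label{lem:bias}
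If $f$ is a form of degree $d\geq1$ in $N$ variables over $\bbF_q$, then
\[
\Bigl|\avg_{\vec x\in\bbF_q^N}\psi(f(\vec x))\Bigr|\leq q^{-\nu(f)}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rank}\ref{itm:trace} we may assume that $q=p$. Let $T$ be multiplication by $f$ on $\calA_N$. For $c\in\bbF_p$ let $n_c$ be the number of solutions to $f(\vec x)=c$.

The algebra of functions $\bbF_p^N\to\bbF_p$ is filtered by degree, and its associated graded algebra is $\calA_N$. Let $S\subset\bbF_p$ have $j$ elements. Multiplication by the function $\prod_{c\in S}(f-c)$ raises degrees by at most $jd$, and the graded map which it induces is $T^j$. The rank of a filtered map is at least the rank of the associated graded map. Comparing kernels, we get
\begin{equation}\label{eqn:levels}
\sum_{c\in S}n_c\leq\dim\ker T^j.
\end{equation}

For $i\geq1$ put $S_i=\{c:n_c\geq i\}$ and $b_i=\#S_i$. A sum of $b$ distinct $p$th roots of unity has modulus at most $[b]$, since its component in any given direction is largest when the roots are consecutive. Hence
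\[
\Bigl|\sum_cn_c\zeta^c\Bigr|\leq\sum_i\Bigl|\sum_{c\in S_i}\zeta^c\Bigr|\leq\sum_i[b_i]=\Delta(V),
\qquad\text{where }V=\bigoplus_iJ_{b_i}.
\]
The module $V$ has dimension $p^N$. The kernel of the $j$th power of its operator has dimension $\sum_i\min\{j,b_i\}$, which is the sum of the $j$ largest $n_c$. By \eqref{eqn:levels} and Lemma~\ref{lem:modules}\ref{itm:kernels} we conclude that $\Delta(V)\leq\Delta(\calA_N)=p^{N-\nu(f)}$.
\end{proof}

\begin{corollary}\label{cor:weighted}
Let $f(\vec z,\vec y)$ be a form of degree $d\geq2$ over $\bbF_q$, and let $f^\flat$ be its part of bidegree $(d-1,1)$. If $w_1$ and $w_2$ are complex functions bounded by $1$ in modulus, then
\[
\Bigl|\avg_{\vec z,\vec y}w_1(\vec z)w_2(\vec y)\psi(f(\vec z,\vec y))\Bigr|\leq q^{-\nu(f^\flat)/4}.
\]
\end{corollary}

\begin{proof}
By two applications of Cauchy's inequality, the fourth power of the left side is at most the average of $\psi(f^\square)$, where
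\[
f^\square=f(\vec z,\vec y)-f(\vec z',\vec y)-f(\vec z,\vec y')+f(\vec z',\vec y').
\]
By Lemma~\ref{lem:bias} it suffices to show that $\nu(f^\square)\geq\nu(f^\flat)$. Set $\vec z'=\vec0$ and $\vec y'=\vec0$. This leaves the terms of $f$ whose degree $i$ in $\vec y$ satisfies $1\leq i\leq d-1$. Give the variables $\vec z$ weight $-1$ and the variables $\vec y$ weight $d-1$. Such a term then has weight $d(i-1)$, so the part of weight zero is $f^\flat$. Now apply parts \ref{itm:degenerate} and \ref{itm:restrict} of Lemma~\ref{lem:rank}.
\end{proof}

\section{Counting functionals of small Jordan rank}\label{sec:repulsion}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:criterion}. Let $\bbF_P$ be the residue field of $P$, let $h=[\bbF_P:\bbF_q]$, and let $\overline{\vec G}$ be the reduction of $\vec G$. Fix an effective divisor $A$, with $A_P=0$, such that all coefficients of $\vec F$ lie in $L(A)$. Put
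\[
\theta=12dR.
\]

Let $E_1$ and $E_2$ be divisors of degrees $e_1,e_2\geq0$, and set $M=(d-1)E_1+E_2+A$. If $\alpha:L(M)^R\to\bbF_q$ is linear, then $\alpha(\vec G(\vec z,\vec y))$ is a form of degree $d$ on the $\bbF_q$-vector space $L(E_1)^{n'}\times L(E_2)^{n''}$. We write $\nu(\alpha)$ for its Jordan rank.

\begin{lemma}\label{lem:degeneration}
There is a constant $C_1\geq0$, independent of $E_1$ and $E_2$, with the following property. Let $\alpha\neq0$, and let $j\geq0$ be the largest integer such that $\alpha$ does not vanish on $L(M-jP)^R$. Then
\[
\nu(\alpha)\geq\theta\bigl(\min\{e_1,\ e_2,\ jh,\ \deg M-jh\}-C_1\bigr).
\]
\end{lemma}

\begin{proof}
For any divisor $D$ and integer $a$, we have the \emph{leading coefficient} map
\[
L(D-aP)\to\bbF_P,\qquad u\mapsto\overline u=\varpi_P^{D_P-a}u\bmod P.
\]
Its kernel is $L(D-(a+1)P)$, and it is onto if $\deg D-(a+1)h\geq2g-1$. By the choice of $j$, there is $\vec\beta\in\bbF_P^R\setminus\{\vec0\}$ such that
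\begin{equation}\label{eqn:beta}
\alpha(\vec u)=\Tr_{\bbF_P/\bbF_q}(\vec\beta\cdot\overline{\vec u})\qquad\text{for all }\vec u\in L(M-jP)^R.
\end{equation}

Put $s_i=(e_i-2g+1)/h-1$ and $b(a)=j-(d-1)a$. Let $I$ be the set of integers $a$ with
\[
0\leq a\leq s_1,\qquad 0\leq b(a)\leq s_2.
\]
These conditions confine $a$ to an interval, and computing its length gives
\[
\#I\geq\frac{\min\{(d-1)s_1,\ s_2,\ j,\ (d-1)s_1+s_2-j\}}{d-1}-1.
\]
So for a suitable constant $C_1$ we have
\begin{equation}\label{eqn:size_of_I}
dh\,\#I\geq\min\{e_1,\ e_2,\ jh,\ \deg M-jh\}-C_1.
\end{equation}

For each $a\in I$ choose $\bbF_q$-subspaces $Z_a\subset L(E_1-aP)$ and $Y_a\subset L(E_2-b(a)P)$ which the leading coefficient maps identify with $\bbF_P$. The sums $\sum_aZ_a$ and $\sum_aY_a$ are direct. We restrict $\alpha\circ\vec G$ to vectors
\[
\vec z=\sum_{a\in I}\vec z_a,\quad\vec y=\sum_{a\in I}\vec y_a,\qquad\text{with }\vec z_a\in Z_a^{n'},\ \vec y_a\in Y_a^{n''},
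\]
and take coordinates with respect to bases of the spaces $Z_a$ and $Y_a$.

Each monomial of the restricted form is a product of one coordinate from each of $\vec z_{a_1},\dotsc,\vec z_{a_{d-1}}$ and $\vec y_a$, for some $a_1,\dotsc,a_{d-1},a\in I$. Its coefficient is the value of $\alpha$ at an element of
\[
L\bigl(M-(a_1+\dotsb+a_{d-1}+b(a))P\bigr)^R.
\]
So the coefficient is zero unless the mean $a^*$ of $a_1,\dotsc,a_{d-1}$ satisfies $a^*\leq a$.

Let $\varphi(a)=(j-a)^2$. This function is strictly convex and strictly decreasing on the interval $[0,j]$, which contains $I$. Give the coordinates of $\vec z_a$ weight $\varphi(a)$, and those of $\vec y_a$ weight $-(d-1)\varphi(a)$. A monomial with nonzero coefficient then has weight
\[
\sum_{i=1}^{d-1}\varphi(a_i)-(d-1)\varphi(a)\geq(d-1)\bigl(\varphi(a^*)-\varphi(a)\bigr)\geq0,
\]
and its weight is zero exactly when $a_1=\dotsb=a_{d-1}=a$. By \eqref{eqn:beta}, the part of weight zero is
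\[
\sum_{a\in I}\alpha(\vec G(\vec z_a,\vec y_a))
=\bigoplus_{a\in I}\Tr_{\bbF_P/\bbF_q}\bigl(\vec\beta\cdot\overline{\vec G}(\overline{\vec z}_a,\overline{\vec y}_a)\bigr).
\]
Lemma~\ref{lem:rank} now gives $\nu(\alpha)\geq h\,\#I\cdot\nu(\vec\beta\cdot\overline{\vec G})$. The reduction of $\vec F$ is good, so $\nu(\vec\beta\cdot\overline{\vec G})\geq d\theta$. The lemma follows from \eqref{eqn:size_of_I}.
\end{proof}

\begin{corollary}\label{cor:test_space}
There is a constant $C_2$ with the following property. If $k$ is real and $0\leq k<\min\{e_1,e_2\}-C_1$, then there is a subspace $W\subset L(M)$ with $\dim W\leq2k+C_2$, such that the only functional $\alpha$ which vanishes on $W^R$ and satisfies $\nu(\alpha)\leq\theta k$ is $\alpha=0$.
\end{corollary}

\begin{proof}
For $0\leq jh\leq\deg M$ let $W_j$ be a complement of $L(M-(j+1)P)$ in $L(M-jP)$. It has dimension at most $h$. Let $W$ be the sum of those $W_j$ for which
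\begin{equation}\label{eqn:ends}
\min\{jh,\ \deg M-jh\}\leq k+C_1.
\end{equation}
Then $\dim W\leq2k+2C_1+2h$. If $\alpha\neq0$ and $\nu(\alpha)\leq\theta k$, then the integer $j$ in Lemma~\ref{lem:degeneration} satisfies \eqref{eqn:ends}, and $\alpha$ does not vanish on $W_j^R$.
\end{proof}

From now on, unless we say otherwise, $E_1=E_2=E$ has degree $e$, and $M=dE+A$.

\begin{definition}\label{def:degree}
A functional $\alpha$ on $L(M)^R$ \emph{factors through} an effective divisor $D$ if it vanishes on $L(M-D)^R$. We write $\deg\alpha$ for the least degree of such a divisor. For real $k\geq0$ we put $\frakA(k)=\{\alpha:\nu(\alpha)\leq\theta k\}$.
\end{definition}

\begin{lemma}\label{lem:repulsion}
Let $k\geq0$.
\begin{enumerate}[(i)]
\item\label{itm:few} We have $\#\frakA(k)\ll q^{2dRk}$.
\item\label{itm:major} There is a constant $C_3\geq0$ such that, if $e>4C_1$ and $2Rk+C_3\leq e/2$, then every $\alpha\in\frakA(k)$ has $\deg\alpha\leq2Rk+C_3$.
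\end{enumerate}
\end{lemma}

\begin{proof}
There are $O(q^{dRe})$ functionals in all, which proves \ref{itm:few} when $2k\geq e-C_1$. Otherwise let $W$ be given by Corollary~\ref{cor:test_space}, with $2k$ in place of $k$. If $\alpha,\alpha'\in\frakA(k)$ then $\nu(\alpha-\alpha')\leq2\theta k$, by Lemma~\ref{lem:rank}\ref{itm:subadditive}. So an element of $\frakA(k)$ is determined by its restriction to $W^R$, and $\#\frakA(k)\leq q^{R(4k+C_2)}$. As $d\geq2$, this proves \ref{itm:few}.

For \ref{itm:major}, put $C_3=RC_2+g+h$. Let $D$ be the least nonnegative multiple of $P$ with $\ell(D)>R(2k+C_2)$. Then $\deg D\leq2Rk+C_3\leq e/2$. Also $k\leq e/4<e/2-C_1$. So we may apply Corollary~\ref{cor:test_space} with $E_1=E$ and $E_2=E-D$, to obtain a subspace $W\subset L(M-D)$.

Let $\alpha\in\frakA(k)$. For $\lambda\in L(D)$ define a functional on $L(M-D)^R$ by $\alpha_\lambda(\vec u)=\alpha(\lambda\vec u)$. Since $\vec G$ is linear in $\vec y$, we have
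\[
\alpha_\lambda(\vec G(\vec z,\vec y))=\alpha(\vec G(\vec z,\lambda\vec y)).
\]
Hence $\nu(\alpha_\lambda)\leq\theta k$, by Lemma~\ref{lem:rank}\ref{itm:restrict}. The map $\lambda\mapsto\alpha_\lambda$ is linear and $\ell(D)>\dim W^R$, so there is $\lambda\neq0$ such that $\alpha_\lambda$ vanishes on $W^R$. It follows that $\alpha_\lambda=0$. As $\lambda L(M-D)=L(M-D-\operatorname{div}\lambda)$, we see that $\alpha$ factors through the effective divisor $D+\operatorname{div}\lambda$, which has the same degree as $D$.
\end{proof}

Given complex functions $w_1$ on $L(E)^{n'}$ and $w_2$ on $L(E)^{n''}$, we set
\begin{equation}\label{eqn:S}
w(\vec x)=w_1(\vec z)w_2(\vec y),\qquad
S(\alpha)=\avg_{\vec x\in L(E)^n}w(\vec x)\,\psi\bigl(\alpha(\vec F(\vec x))\bigr).
\end{equation}

\begin{corollary}\label{cor:minor}
For $0\leq m\leq e/2$ we have, uniformly in $w_1$ and $w_2$,
\[
\sum_{\deg\alpha>m}|S(\alpha)|\ll q^{-m}\max|w|.
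\]
\end{corollary}

\begin{proof}
We may assume that $\max|w_1|=\max|w_2|=1$. We may also assume that $e>4C_1$, since otherwise both $m$ and the number of terms are bounded. Corollary~\ref{cor:weighted} gives $|S(\alpha)|\leq q^{-\nu(\alpha)/4}$, and $\theta/4=3dR$. By Lemma~\ref{lem:repulsion}\ref{itm:few}, for every $k\geq0$ we therefore have
\begin{equation}\label{eqn:tail}
\sum_{\alpha\notin\frakA(k)}|S(\alpha)|
\leq\sum_{i=0}^\infty\#\frakA(k+i+1)\,q^{-3dR(k+i)}
\ll q^{-dRk}.
\end{equation}
As $\#\frakA(0)\ll1$, the sum over all $\alpha$ is $O(1)$. This settles the case $m<C_3$. If $m\geq C_3$, take $k=(m-C_3)/(2R)$. By Lemma~\ref{lem:repulsion}\ref{itm:major}, no $\alpha$ with $\deg\alpha>m$ lies in $\frakA(k)$. Since $dRk\geq m-C_3$, the result follows from \eqref{eqn:tail}.
\end{proof}

\section{The major arcs}\label{sec:major}

We keep the notation \eqref{eqn:S}. We may assume that $e$ is large, since for bounded $e$ the counting functions in Theorem~\ref{thm:criterion} are bounded. By orthogonality,
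\begin{equation}\label{eqn:orthogonality}
\sum_{\substack{\vec x\in L(E)^n\\ \vec F(\vec x)=\vec0}}w(\vec x)
=q^{(n-dR)e+(n-R)(1-g)-R\deg A}\sum_\alpha S(\alpha).
\end{equation}

Let $D$ and $D'$ be effective divisors of degree at most $e/2$. The intersection of $L(M-D)$ and $L(M-D')$ is $L(M-\max\{D,D'\})$. Comparing dimensions by Riemann--Roch, we see that their sum is $L(M-\min\{D,D'\})$. So each $\alpha$ with $\deg\alpha\leq e/2$ has a least divisor $D(\alpha)$ among those of degree at most $e/2$ through which it factors. For $\deg D\leq e/2$ put
\[
a(D)=\sum_{D(\alpha)=D}S(\alpha).
\]
Summing over the functionals which factor through $D$ gives
\begin{equation}\label{eqn:congruence}
\sum_{0\leq D'\leq D}a(D')=q^{R\deg D}\avg_{\vec x\in L(E)^n}w(\vec x)\,\mathbf 1\bigl[\vec F(\vec x)\in L(M-D)^R\bigr].
\end{equation}
The condition on the right says that $v(F_r(\varpi_v^{E_v}\vec x))\geq D_v-A_v$ for all $r$ and $v$. It depends only on the residues of the vectors $\varpi_v^{E_v}\vec x$ modulo $\varpi_v^{D_v}$.

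Let $(\mu_v)$ be either of the two families of measures from \S\ref{sec:main}. For $k\geq0$ put
\[
\rho_v(k)=q_v^{Rk}\,\mu_v\{\vec x\in O_v^n:v(F_r(\vec x))\geq k-A_v\text{ for all }r\},
\]
and put $\rho_v(-1)=0$. Note that $\rho_v(0)$ is positive, and equal to $1$ for almost all $v$. Set
\[
a_0(D)=\prod_v\bigl(\rho_v(D_v)-\rho_v(D_v-1)\bigr),
\quad\text{so that}\quad
\sum_{0\leq D'\leq D}a_0(D')=\prod_v\rho_v(D_v).
\]
These quantities do not depend on $E$. If $\sum_D|a_0(D)|$ converges, then the limits \eqref{eqn:sigma} exist, their product converges absolutely, and
\begin{equation}\label{eqn:euler}
\sum_{D\geq0}a_0(D)=\prod_v\lim_{k\to\infty}\rho_v(k)=q^{R\deg A}\prod_v\sigma_v.
\end{equation}
By Hensel's lemma, $\sigma_v>0$ if the support of $\mu_v$ contains a nonsingular zero of $\vec F$. So the positivity statements in Theorem~\ref{thm:criterion} will also follow from this convergence.

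\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
First let $w$ be the indicator function of the condition that $\varpi_v^{E_v}\vec x\in\Omega_v$ for all $v$. This is a product of functions of single coordinates. For $\deg D\leq e/2$ and large $e$, Riemann--Roch shows that the map
\[
L(E)\to\prod_vO_v/\varpi_v^{\max\{D_v,m_v\}}O_v,\qquad u\mapsto(\varpi_v^{E_v}u)_v,
\]
is onto. So the right side of \eqref{eqn:congruence} equals $\prod_v\rho_v(D_v)$, and hence $a(D)=a_0(D)$. By Corollary~\ref{cor:minor},
\[
\sum_{m<\deg D\leq e/2}|a_0(D)|\ll q^{-m}.
\]
Letting $e\to\infty$, we obtain $\sum_{\deg D>m}|a_0(D)|\ll q^{-m}$ for every $m\geq0$. We use this bound and Corollary~\ref{cor:minor} with $m=e/2$, to get
\[
\sum_\alpha S(\alpha)=\sum_{D\geq0}a_0(D)+O(q^{-e/2}).
\]
Together with \eqref{eqn:orthogonality} and \eqref{eqn:euler}, this proves \eqref{eqn:HL} with $\delta=\frac12$.

Now let $K=\bbF_q(t)$, $E=e\infty$ and $\varpi_\infty=t^{-1}$. Let $w(\vec x)=\prod_iq\Lambda(x_i)$ if every $x_i$ is monic of degree $e$, and let $w(\vec x)=0$ otherwise. Then $\max|w|\ll e^n$, and the left side of \eqref{eqn:orthogonality} is $q^n$ times the left side of \eqref{eqn:primes}.

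We use the prime polynomial theorem in the following form, which is a consequence of Weil's Riemann hypothesis; see Hayes~\cite{hayes} and Rhin~\cite{rhin}. Let $Q$ be monic and let $s\geq0$. Sum $\Lambda$ over the monic polynomials of degree $e\geq s$ which lie in a given invertible class modulo $Q$ and whose $s$ coefficients after the leading one are prescribed. The result is
\[
\frac{q^{e-s}}{\#(\bbF_q[t]/Q)^\times}+O\bigl((s+\deg Q+1)q^{e/2}\bigr).
\]
The sum of $\Lambda$ over all monic polynomials of degree $e$ is $q^e$, and those not coprime to $Q$ contribute at most $\deg Q$.

Let $\deg D\leq m\leq e/2$. There are at most $q^m$ residue classes modulo $D$. So under the weight $w$, the residues of each coordinate are distributed as under the measures $\mu_v$, up to an error $O((m+1)q^{m-e/2})$ in total variation. Hence the right side of \eqref{eqn:congruence} is
\[
\prod_v\rho_v(D_v)+O\bigl((m+1)q^{(R+1)m-e/2}\bigr).
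\]
M\"obius inversion recovers $a(D)$ from at most $2^m$ of these sums, and there are $O(q^m)$ divisors $D$. Provided that $e\geq(2R+10)m$, we deduce that
\begin{equation}\label{eqn:prime_major}
\sum_{\deg D\leq m}|a(D)-a_0(D)|\ll q^{(R+4)m-e/2}\leq q^{-m}.
\end{equation}

Taking $e=(2R+10)m$ here and in Corollary~\ref{cor:minor} shows that $\sum_{\deg D=m}|a_0(D)|\ll m^nq^{-m}$ for all large integers $m$. In particular $\sum_D|a_0(D)|$ converges. For general $e$ we take $m=\lfloor e/(2R+10)\rfloor$. Then \eqref{eqn:prime_major} and Corollary~\ref{cor:minor} give
\[
\sum_\alpha S(\alpha)=\sum_{D\geq0}a_0(D)+O(e^nq^{-m}).
\]
Now \eqref{eqn:primes} follows from \eqref{eqn:orthogonality} and \eqref{eqn:euler}.
\end{proof}

\section{Constructing a form of large Jordan rank}\label{sec:construction}

It remains to prove Proposition~\ref{prop:construction}. We work over $\bbF_p$, and implied constants are absolute. We first note that it is enough to find many Jordan blocks of size greater than one.

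\begin{lemma}\label{lem:long_blocks}
Let $f$ be a form of positive degree in $N$ variables, and let $a\geq2$. Suppose that the Jordan blocks of size at least $a$ make up a proportion at least $\eta$ of $\dim\calA_N$. Then $\nu(f)\geq\eta a^2/(2p^2\log p)$.
\end{lemma}

\begin{proof}
For $2\leq c\leq p$ we have $[c]=\sum_{i=0}^{c-1}\cos\bigl((c-1-2i)\pi/p\bigr)$. Since $1-\cos x\geq2x^2/\pi^2$ for $|x|\leq\pi$, it follows that
\[
1-\frac{[c]}c\geq\frac{2(c^2-1)}{3p^2}\geq\frac{c^2}{2p^2}.
\]
Hence $p^{-\nu(f)}\leq1-\eta a^2/(2p^2)$.
\end{proof}

For a form $f$ in $N$ variables, let $r(f)$ be the rank of multiplication by $f$ on $\calA_N$, divided by $p^N$. If $f$ and $f'$ have no variables in common then $r(ff')=r(f)r(f')$. If $f$ has positive degree, then the blocks of size at least $2$ make up a proportion at least $r(f)$ of the dimension.

\begin{lemma}\label{lem:amplify}
Let $f$ have positive degree, and let $f^{\oplus s}$ be the direct sum of $s$ copies of $f$. Then $r(f^{\oplus s})\geq\frac12\bigl(1-(1-r(f))^s\bigr)$.
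\end{lemma}

\begin{proof}
The module attached to $f^{\oplus s}$ is a direct sum of $s$-fold tensor products of Jordan blocks. The products in which every factor is $J_1$ make up a proportion at most $(1-r(f))^s$ of the dimension. In any other product the number of blocks is at most half the dimension, by Lemma~\ref{lem:modules}\ref{itm:blocks}. So the rank is at least half the dimension.
\end{proof}

Let $b$ be the least power of $p$ with $b\geq16$. Then $b<16p$.

\begin{lemma}\label{lem:symmetric}
Let $m=cb^j$, where $1\leq c<b$ and $j\geq0$. Put $Q=b^{j+1}$ and $N=6Q^2$. Then the elementary symmetric polynomial $\epsilon_m$ of degree $m$ in $N$ variables satisfies $r(\epsilon_m)\geq1/(2b)$.
\end{lemma}

\begin{proof}
We filter $\calA_N$ by subspaces stable under all the elementary symmetric polynomials $\epsilon_k$. The rank of $\epsilon_m$ is at least the sum of its ranks on the successive quotients. For $u\geq0$ let $V_u$ be the space with basis $v_0,\dotsc,v_u$ on which
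\[
\epsilon_kv_i=\binom{i+k}{k}v_{i+k},
\]
where $v_i=0$ if $i<0$ or $i>u$. Put $V_{-1}=0$.

We claim that $\bbF_p[z_1,\dotsc,z_s]/(z_1^2,\dotsc,z_s^2)$ has a filtration with $\binom s{\lfloor s/2\rfloor}$ nonzero quotients, each of the form $V_u$. For $s=0$ the space is $V_0$. When we adjoin a variable $z$, a quotient $V_u$ is replaced by $V_u\oplus zV_u$, on which the new $\epsilon_k$ acts as $\epsilon_k+z\epsilon_{k-1}$. By Pascal's rule, the vectors $v_i+zv_{i-1}$ for $0\leq i\leq u+1$ span a stable subspace isomorphic to $V_{u+1}$. The quotient by this subspace has basis $zv_0,\dotsc,zv_{u-1}$, and is isomorphic to $V_{u-1}$. So the nonzero quotients correspond to the walks of $s$ steps $\pm1$ which start at $0$ and stay nonnegative. There are $\binom s{\lfloor s/2\rfloor}$ of these, as claimed. This number is at most $2^s/\sqrt{s+1}$.

The ideals $(z^{2i})$ filter $\bbF_p[z]/(z^p)$, with $\lfloor p/2\rfloor$ quotients isomorphic to $\bbF_p[z]/(z^2)$, and one more quotient $\bbF_p$ if $p$ is odd. Taking tensor products, we obtain a filtration of $\calA_N$ with quotients
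\[
\bbF_p[z_i:i\in S]/(z_i^2:i\in S),\qquad S\subset\{1,\dotsc,N\},
\]
on which the variables outside $S$ act as zero. If we choose a quotient with probability proportional to its dimension, then each $i$ lies in $S$ independently with probability $2\lfloor p/2\rfloor/p\geq\frac23$. For this binomial distribution the mean of $1/(\#S+1)$ is at most $3/(2N)$. By the claim and Cauchy's inequality, $\calA_N$ has a filtration with at most
\begin{equation}\label{eqn:factors}
p^N\Bigl(\frac3{2N}\Bigr)^{1/2}=\frac{p^N}{2Q}
\end{equation}
nonzero quotients, each of the form $V_u$.

Suppose that the coefficient of $b^j$ in the base $b$ expansion of $i$ is zero. Then no carry occurs when $i$ and $m$ are added in base $p$, so $p\nmid\binom{i+m}m$. Each interval $[kQ,(k+1)Q)$ contains $Q/b$ such integers $i$, and for each of them it also contains $i+m$. Hence the rank of $\epsilon_m$ on $V_u$ is at least
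\[
\Bigl\lfloor\frac{u+1}Q\Bigr\rfloor\frac Qb\geq\frac{\dim V_u-Q}b.
\]
Summing over the quotients and using \eqref{eqn:factors} proves the lemma.
\end{proof}

\begin{corollary}\label{cor:every_degree}
For each $m\geq1$ there is a form $f$ of degree $m$, in at most $96b^3m^2$ variables, with $r(f)\geq\frac14$.
\end{corollary}

\begin{proof}
We show by induction on $j$ that for $0\leq m<b^j$ there is a form $f_m$ of degree $m$, in at most $96b^{2j+1}$ variables, with $r(f_m)\geq\frac14$. The corollary follows on choosing $j$ with $b^{j-1}\leq m<b^j$. For $j=0$ we take $f_0=1$.

Let $b^j\leq m<b^{j+1}$, and write $m=cb^j+m'$ with $1\leq c<b$ and $0\leq m'<b^j$. Multiply the form of degree $cb^j$ from Lemma~\ref{lem:symmetric} by a copy of $f_{m'}$ in new variables. The product has $r\geq1/(8b)$. Let $f_m$ be the direct sum of $8b$ copies of this product. By Lemma~\ref{lem:amplify} we have $r(f_m)\geq\frac12(1-\exp(-1))>\frac14$. Since $b\geq16$, the number of variables is at most
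\[
8b\bigl(6b^{2j+2}+96b^{2j+1}\bigr)\leq96b^{2j+3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Suppose first that $p<2d$. Let $f(\vec z)$ be the form of degree $d-1$ given by Corollary~\ref{cor:every_degree}, which has $O(p^3d^2)$ variables. For a new variable $y$ we have $r(yf)=(1-1/p)\,r(f)\geq\frac18$. Lemma~\ref{lem:long_blocks} with $a=2$ gives $\nu(yf)\geq1/(4p^2\log p)$. Let $\Phi$ be the direct sum of $\lceil4p^2\log p\rceil$ copies of $yf$. Then $\nu(\Phi)\geq1$ by Lemma~\ref{lem:rank}\ref{itm:additive}, and the number of variables is $O(p^5d^2\log p)=O(\kappa d^2)$.

Suppose now that $p\geq2d$. Multiplication by $yz^{d-1}$ on $\bbF_p[y,z]/(y^p,z^p)$ divides the monomials into chains, and these chains span the Jordan blocks. A monomial $y^iz^j$ with $i,j<p/2$ lies in a chain of length at least $a=\lfloor p/(2d)\rfloor+1$, where $a\geq2$ and $a>p/(2d)$. At least a quarter of all monomials are of this kind. Lemma~\ref{lem:long_blocks} gives $\nu(yz^{d-1})\geq1/(32d^2\log p)$, and we let $\Phi$ be the direct sum of $\lceil32d^2\log p\rceil$ copies of $yz^{d-1}$.
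\end{proof}

\end{document}
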